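\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Bun}{\mathfrak{B}un}
\newcommand{\virt}{^{\mathrm{vir}}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Sec}{Sec}

\newtheorem{prop}{Proposition}[section]
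\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Reduced GW invariants for normal crossings pairs]{Algebraic reduced
Gromov-Witten invariants of all genera for simple normal crossings pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zinger \cite{Zin08,Zin09} introduced reduced genus one Gromov-Witten (GW)
invariants and compared them with the standard ones. Algebraic proofs were
given by Chang and Li \cite{CL} for the quintic and by Lee and Oh
\cite{LO,LO2} for complete intersections. Koyama \cite{Koy} found a
logarithmic analogue in genus one for toric threefolds. Here we construct a
reduced virtual class for stable log maps to any projective simple normal
crossings pair, in every genus and for all contact orders, and we prove the
comparison theorem in dimension at most $3$. For threefolds, a marked point of
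contact order $m$ contributes the factor $\sin(mu/2)/(mu/2)$. The main theorem
of \cite{LO} is the case of genus one, a complete intersection and the empty
divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All stacks are defined over $\CC$, and Chow groups have rational coefficients.
Let $X$ be a smooth projective variety of dimension $N$, and let
$D=\sum_{j\in J}D_j$ be a simple normal crossings divisor, possibly empty. Fix
a curve class $\beta\neq0$ and contact orders $v_1,\dots,v_k\in\NN^J$ with
$\sum_iv_{ij}=D_j\cdot\beta$. The moduli space $M_g$ of genus $g$ stable log
maps with these data \cite{GS,Che,AC} has a virtual class of dimension
\[
e=\delta+(1-g)(N-3)+k,\qquad \delta:=c_1(T_X(-\log D))\cap\beta .
\]
The $i$-th marked point maps to $X_i:=\bigcap_{v_{ij}>0}D_j$, which is $X$ if
$v_i=0$. For $\alpha\in H^*(\prod_iX_i)$ the log GW invariant is
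\[
GW_g(\alpha):=\int_{[M_g]\virt}ev^*\alpha\in\QQ .
\]
A component of the domain which is contracted in $X$ is called a \emph{ghost}.
Because of ghosts, curves of lower genus contribute to $GW_g$. In
\S\ref{ss:model} we define a closed substack $M_g^{red}\subset M_g$ by asking
that the germ of the map along its ghosts be smoothable, and we give it a class
of dimension $e$. The reduced invariant is
\[
GW^{red}_g(\alpha):=\int_{[M^{red}_g]\virt}ev^*\alpha\in\QQ .
\]
Let $m_i$ be the greatest common divisor of the entries of $v_i$, with $m_i=0$
if $v_i=0$. Put $\sS(u):=\frac{\sin(u/2)}{u/2}$.

\begin{theo}\label{main}
The following hold for all $(X,D)$, $\beta$, $v_1,\dots,v_k$ and $\alpha$.
\begin{enumerate}
\item If $\dim X\le2$, then $GW_g(\alpha)=GW_g^{red}(\alpha)$ for every $g$.
\item If $\dim X=3$, then
\[
\sum_{g\ge0}GW_g(\alpha)\,u^{2g}
=\sum_{h\ge0}GW^{red}_h(\alpha)\,u^{2h}\,\sS(u)^{2h-2+\delta}
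\prod_{i=1}^k\sS(m_iu).
\]
\item We have $[M_0^{red}]\virt=[M_0]\virt$. If $X\subset\PP^n$ is a complete
intersection and $D=\varnothing$, then $[M_1^{red}]\virt$ is the reduced class
of \cite{CM,LO}.
\end{enumerate}
Statements {\rm(1)} and {\rm(2)} already hold for the cycles $ev_*[M_g]\virt$
and $ev_*[M_h^{red}]\virt$ in $A_e(\prod_iX_i)$.
\end{theo}

\noindent The coefficient of $u^2$ in (2) is
\begin{equation}\label{genusone}
GW_1(\alpha)-GW_1^{red}(\alpha)
=\frac{2-c_1(T_X(-\log D))\cap\beta-\sum_im_i^2}{24}\,GW_0(\alpha).
\end{equation}
Together with (1) and (3), this contains \cite[Theorem 1.1]{LO}.

For $D=\varnothing$ and $g=1$, the comparison is due to Zinger
\cite{Zin08,Zin09} in symplectic geometry. Algebraic proofs, which rest on the
desingularization of \cite{VZ,HL}, were given for the quintic \cite{CL}, for
Calabi-Yau threefolds \cite{CM} and for complete intersections \cite{LO,LO2}.
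For $D=\varnothing$ and higher genus, reduced invariants have been defined in
\cite{HL2,CMMP,Xu}, where the comparison is stated as a conjecture. The factor
$\sS(u)^{2h-2+\delta}$ is Pandharipande's degenerate contribution \cite{Pan}.
Formulas involving it are known for other curve counts \cite{Zin11,ES,Nes}.

Less is known for $D\ne\varnothing$. Reduced genus one theories were
constructed for toric pairs in \cite{RSW} and for smooth hyperplane sections in
\cite{BNR}. The closest result to \eqref{genusone} is that of Koyama
\cite{Koy}, which relates the genus one log invariants of a toric threefold,
relative to its toric boundary, to well-spaced counts. The factors $\sS(m_iu)$
appear in Bousseau's calculation for Hirzebruch surfaces \cite{Bou}, which is
the one explicit integral we shall quote.

\subsection{Local model and reduced class}\label{ss:model}

Write $M=M_g$. The pair $(X,D)$ has a smooth morphism to
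$\cA:=[\mathbb A^1/\Gm]^J$, and $[M]\virt$ is the virtual pullback of the
fundamental class of a stack $\fB$ of log maps to $\cA$. Smooth curves which do
not map into the boundary form a dense open substack $\fB^\circ\subset\fB$. In
Section \ref{s:model} we construct a factorization
\[
M\xrightarrow{\ p\ }Z\longrightarrow\fB
\]
with the following properties.
\begin{enumerate}
\item Both morphisms are quasi-smooth, so that $[M]\virt=p^![Z]\virt$.
\item $Z$ remembers the map to $X$ only to finite order, along the ghosts and
at finitely many further points.
\item $Z\to\fB$ is smooth wherever all connected ghost curves have arithmetic
genus zero. In particular it is smooth over $\fB^\circ$.
\end{enumerate}

\begin{defi}\label{def:red}
Let $Z^{red}\subset Z$ be the closure of the preimage of $\fB^\circ$. We put
\[
M^{red}:=p^{-1}(Z^{red}),\qquad [M^{red}]\virt:=p^![Z^{red}]\in A_e(M^{red}).
\]
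\end{defi}

\noindent This makes sense in every dimension, and it does not depend on the
choice of $Z$ (Corollary \ref{indep}). By (3), it agrees with $[M]\virt$ away
from the maps with a ghost curve of positive genus.

\subsection{Decomposition}

A \emph{comb of genus $h$} is a smooth genus $h$ curve, not mapping into the
boundary, with some connected ghost curves attached, each at one point and each
carrying at most one marked point. In Section \ref{s:structure} we decompose
\begin{equation}\label{decomp}
[M]\virt=[M^{red}]\virt+\sum_{h<g}A^h+A^{rest}.
\end{equation}
For $N=3$ the class $A^h$ accounts for the combs of genus $h$, and for $N\le2$
it is zero by definition. We prove that
\begin{align}
ev_*A^{rest}&=0 && (N\le3),\label{A:rest}\\
ev_*A^h&=c_{g,h}\,ev_*[M_h^{red}]\virt && (N=3),\label{A:comb}
\end{align}
where the rational numbers $c_{g,h}$ satisfy
\begin{equation}\label{A:const}
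1+\sum_{g>h}c_{g,h}u^{2g-2h}=\sS(u)^{2h-2+\delta}\prod_i\sS(m_iu).
\end{equation}
These four equations give Theorem \ref{main} (1) and (2). Part (3) is proved in
Section \ref{s:red}, equation \eqref{A:rest} in Section \ref{s:rest}, and
equations \eqref{A:comb} and \eqref{A:const} in Section \ref{s:comb}.

\subsection{Remark}

As in \cite{CL,LO}, most contributions vanish by a dimension count and the
remaining constants are computed in examples. The boundary causes a new
difficulty in the first step. A ghost at a triple point of $D$ carries a curve
in $\Gm^3$, and such curves can move in families of excess dimension. We bound
instead the dimension of their boundary values, which form an isotropic subset
of a symplectic torus. This isotropy is the idea behind Parker's lagrangian
correspondences \cite{Par}.

We do not treat descendants or the comparison for $N\ge4$, where even Zinger's
genus one formula has a different shape. We also do not claim that Definition
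\ref{def:red} agrees with the definitions of \cite{HL2,CMMP,Xu} for $g\ge2$, or
with those of \cite{RSW,BNR}.

\section*{Notations}

\[
\begin{array}{l|l}
\hline
T & \text{the log tangent bundle } T_X(-\log D)=T_{X/\cA}\\
\pi,\ f & \text{the projection of a family of curves $C$, and a map to $X$}\\
G & \text{the union of the ghost components of a fibre}\\
\fM & \text{the stack of stable weighted curves}\\
\fA,\ \fB & \text{weighted curves with a map, or a log map, to }\cA\\
\Xi=(\cL,\eta) & \text{a ghost divisor}\\
\Sec(\Theta) & \text{the derived stack of lifts of }\Theta\to\cA\text{ to }X\\
g_x,\ \ell_x,\ k_x & \text{genus, numbers of attaching branches and of marked}\\
 & \text{points of a cluster }x\\
\fN,\ M',\ Z' & \text{analogues of $\fA$, $M$, $Z$ for the non-ghost part}\\
\fK_h & \text{the stack of combs of genus }h\\
W_\cl,\ W_Y & \text{classical truncation of $W$, and base change to }Y\\
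\hline
\end{array}
\]

\section{Local models along ghost components}\label{s:model}

\subsection{Intersection theory}

Fibre products are derived unless we say otherwise. We use Chow groups of
derived Artin stacks \cite{Kha}, through the following facts.
\begin{itemize}
\item[(I1)] $A_*(W)=A_*(W_\cl)$. For stacks of finite type with affine
stabilizers these are Kresch's groups \cite{Kre}. Thus the excision sequence is
right exact, $A_d(W)=0$ for $d>\dim W$, and the groups of a Deligne-Mumford
stack are generated by closed substacks.
\item[(I2)] Proper morphisms of Deligne-Mumford type have pushforwards. A
quasi-smooth morphism $q$ and its base changes have Gysin maps $q^!$. These are
functorial and commute with pushforwards, Chern classes and exterior products.
They extend smooth pullback and virtual pullback.
\item[(I3)] (Excess formula.) If $q:W\to S$ and $q_\cl:W_\cl\to S$ are both
quasi-smooth, then $h^1(T_{W_\cl/S})\to h^1(T_{W/S}|_{W_\cl})$ is injective
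with locally free cokernel. The map $q^!$ is $q_\cl^!$ followed by the Euler
class of this cokernel.
\end{itemize}
Two quasi-smooth morphisms $M\to Z_1$ and $M\to Z_2$ are \emph{joined by a
roof} if they factor through one morphism $M\to Z^+$, with both $Z^+\to Z_i$
smooth. Classes on $Z_1$ and $Z_2$ with equal pullbacks to $Z^+$ then have
equal pullbacks to $M$.

\subsection{Log maps to the Artin fan}

Let $\fM$ be the stack of prestable $k$-pointed genus $g$ curves whose
components $F$ are weighted by effective classes $\beta_F$ of sum $\beta$, such
that the components of weight zero are stable \cite{Cos}. These components are
the ghosts. \'Etale locally there is an effective relative divisor $A$ which
meets exactly the non-ghost components. It is semiample and defines the
contraction $\tau:C\to C^\flat$ of the ghosts, with
$\tau_*\cO_C=\cO_{C^\flat}$. The family $C^\flat$ need not be flat.

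A map $C\to\cA$ is a collection of line bundles with sections
$(L_j,s_j)_{j\in J}$. Let $\fA$ be the classical stack of such maps with
$\deg L_j|_F=D_j\cdot\beta_F$. We impose two open conditions which hold for
maps to $X$: at most $N$ of the $s_j$ vanish at any point, and at most $N-1$
vanish identically on any non-ghost component. Let $\fB$ be the stack of basic
log enhancements of objects of $\fA$ with contact orders $v_i$. We use the
following standard facts.
\begin{itemize}
\item[(L1)] $\fB\to\fA$ is proper and representable. This is the properness
theorem of \cite{GS,Che,AC}, applied to the curve with the log structure pulled
back from $\cA$ as target.
\item[(L2)] $\fB$ is log smooth. The dense open substack $\fB^\circ$ with
trivial log structure consists of the smooth curves with
$\operatorname{div}s_j=\sum_iv_{ij}p_i$. The derived stack $\Sec(C)$ of lifts
to $X$ with $f_*[F]=\beta_F$ is quasi-smooth over $\fB$, its truncation is $M$,
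and the pullback of $[\fB]$ is $[M]\virt$ \cite{AW}. We also denote this
derived stack by $M$.
\item[(L3)] A point of $\fB$ gives, on the normalization of each component $F$,
nonzero rational sections $\sigma_{F,j}$ of $L_j$, equal to $s_j$ if
$s_j|_F\ne0$. Their zeros and poles are special points. Let $\nu_q\in\ZZ^J$ be
the vector of orders at $q$, the \emph{slope}. Then $\nu_{p_i}=v_i$. At the
branches $q\in F$ and $q'\in F'$ of a node we have $\nu_{q'}=-\nu_q$, and for
suitable local coordinates the leading coefficients of $\sigma_{F,j}$ and
$\sigma_{F',j}$ agree for all $j$. There are \emph{positions} $V_F\in\NN^J$
such that $V_{F,j}>0$ exactly when $s_j|_F=0$, and $V_{F'}-V_F$ is a positive
integer multiple of $\nu_q$.
\end{itemize}
One obtains (L3) by pulling back to a standard log point; see
\cite[Section 1]{GS}. The \emph{type} of a point of $\fB$ consists of the
weighted dual graph, the slopes and the supports of the $V_F$. There are
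finitely many types.

\subsection{Ghost divisors}

By a \emph{divisor} $\Xi=(\cL,\eta)$ on a family of weighted curves we mean a
line bundle with a section which does not vanish identically on any non-ghost
component of a fibre. We identify $\Xi$ with the derived zero locus of $\eta$.

\begin{defi}
A divisor is a \emph{ghost divisor} if, in every geometric fibre,
\begin{enumerate}
\item $\eta$ vanishes on $G$, and to order at least $2$ along the non-ghost
branches at all nodes and marked points;
\item $H^1(G,\cL^{-r})=0$ for all $r\ge1$.
\end{enumerate}
\end{defi}

\begin{lemm}\label{chart}
Let $K$ be the derived moduli space of stable maps
$\overline M_{g,k}(X,\beta)$. There is a factorization $K\to S\to\fM$ such that
$S$ is smooth over $\fM$, is of finite type with affine stabilizers, and
carries a ghost divisor.
\end{lemm}

\begin{proof}
Fix an ample bundle $\cO_X(1)$. It suffices to weight the components by their
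degrees $d_F$. Put $\omega=\omega_C(\sum p_i)$. For $a\gg0$, let $\fP$ be the
stack of weighted curves with a line bundle $\cN$ of degree
$ad_F-\deg\omega|_F$ on each $F$. It is smooth over $\fM$. A twist
$\cN\otimes\omega^b$ is very ample without higher cohomology, so $\fP$ is the
quotient of a quasi-projective scheme by a linearized action of a general
linear group. Hence it has affine stabilizers, and every coherent sheaf on it
is a quotient of a vector bundle.

Let $I$ be the ideal of the nodes and marked points. Choose a surjection
$P\to\pi_*(I\cN)$ from a vector bundle of weight one for the scalar
automorphisms of $\cN$. \'Etale locally $\cN=\cN_0(aA)$, where $\deg A|_F=d_F$
and $\cN_0$ is the universal bundle over a stack of finite type independent of
$a$. The bundle $\cO(A)$ comes from a relatively ample bundle on $C^\flat$.
Serre's theorem for $\tau_*(I\cN_0)$ therefore shows that, for $a\gg0$, the
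sections in $P$ define a nonconstant rational map on every non-ghost component
of every fibre.

Map $K$ to $\fP$ by $\cN=\omega^{-1}\otimes f^*\cO_X(a)\otimes\pi^*H$, where
$H$ is a high power of the ample determinant bundle of
\cite[Section 4.3]{FP}. Then $\cO(1)$ is ample on the bundle of rank one
quotients of $P|_K$, in the sense that a power descends to an ample bundle on
the coarse space. The images of the non-ghost components form a family of
curves of dimension at most $\dim K_\cl$. So for large and divisible $r$, a
general section of $\cO(r)$ vanishes identically on none of them. By Serre
vanishing it extends from $K_\cl$ to $K$.

This section lifts $K$ to the total space of $\operatorname{Sym}^rP$. There we
have a tautological section $\eta$ of $I^r\cN^r\subset\cL:=\cN^r$. Let $S$ be
the open substack on which $(\cL,\eta)$ is a divisor. On $G$, the bundle
$\cL^{-1}$ is numerically the $r$-th power of the ample bundle $\omega|_G$.
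Hence $(\cL,\eta)$ is a ghost divisor for $r\gg0$.
\end{proof}

\subsection{The stack $Z$}

For a divisor $\Theta$, let $\Sec(\Theta)$ be the derived stack of lifts of
$\Theta\to\cA$ to $X$ whose image is finite in each fibre. We use the same
notation for ghost curves and for sections. This stack is algebraic of finite
type over the base, with unipotent relative stabilizers. Indeed, a finite
subset of $X$ has an affine neighbourhood $U$ which is a complete intersection
in an affine space and on which each $D_j$ has an equation. A lift to $U$
consists of a map to $U$ and trivializations of the $L_j$ which take the $s_j$
to these equations. Such data form a finite limit of total spaces of the
perfect complexes $R\pi_*\cO_\Theta$ and $R\pi_*(L_j^{\pm1}|_\Theta)$.

The relative tangent complex of $\Sec(\Theta)$ is $R\Gamma(\Theta,f^*T)$, of
amplitude $[-1,1]$. If $G_\Theta$ is the union of the components of a fibre
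which lie in $\Theta$, then
\begin{equation}\label{H1}
H^1(\Theta,\mathcal F)=H^1(G_\Theta,\mathcal F)
\end{equation}
for every vector bundle $\mathcal F$, because
$\cO_{\Theta_\cl}\to\cO_{G_\Theta}$ has a kernel of finite length. Moreover
$f^*T$ is trivial on $G_\Theta$.

Take $S$ and $\Xi$ from Lemma \ref{chart}, and put
\[
Z:=\Sec(\Xi)\quad\text{over }S\times_\fM\fB .
\]
The morphism $p$ is the composite $M\to M\times_\fM S\to Z$. The first arrow is
a section of a smooth morphism. The second is restriction, with relative
tangent complex $R\Gamma(C,f^*T\otimes\cL^{-1})$. Hence $p$ is quasi-smooth.
Property (3) of \S\ref{ss:model} follows from \eqref{H1}.

\begin{lemm}\label{smooth}
Let $\Xi=(\cL,\eta)$ be a divisor with $H^1(G,\cL^{-r})=0$ for all $r\ge1$ in
every fibre.
\begin{enumerate}
\item For every divisor $\Xi'$, the restriction $\Sec(\Xi+\Xi')\to\Sec(\Xi)$ is
smooth.
\item Every point of $\Sec(\Xi)$ over an Artin local ring is the restriction of
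a lift defined on the formal completion of $C$ along $\Xi$.
\end{enumerate}
\end{lemm}

\begin{proof}
The relative tangent complex in (1) is $R\Gamma(\Xi',f^*T\otimes\cL^{-1})$. By
\eqref{H1} its $H^1$ is $H^1(G_{\Xi'},\cL^{-1})^{\oplus N}$, a quotient of
$H^1(G,\cL^{-1})^{\oplus N}=0$.

For (2), the inclusion $r\Xi\subset(r+1)\Xi$ is a square-zero extension. The
obstruction to extending a lift lies in $H^1(\Xi,f^*T\otimes\cL^{-r})=0$. Since
$C$ is noetherian, the colimit of the $r\Xi$ is the classical formal
completion.
\end{proof}

\begin{coro}\label{indep}
$M^{red}$ and $[M^{red}]\virt$ do not depend on $S$, $\Xi$ or the lift
$M\to S$.
\end{coro}

\begin{proof}
For two choices, $\Sec(\Xi_1+\Xi_2)$ over $S_1\times_\fM S_2\times_\fM\fB$ is a
roof by Lemma \ref{smooth}. Taking the closure of the preimage of $\fB^\circ$
commutes with smooth pullback.
\end{proof}

\section{Structure of the local model}\label{s:structure}

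\subsection{Cutting off the ghosts}

A \emph{cluster} of a weighted curve is a connected component of the union of
its ghosts, nodes and marked points. It is a connected ghost curve, a node or a
marked point. For a cluster $x$, let $g_x$ be its arithmetic genus (zero for a
point) and $k_x$ its number of marked points. Let $\ell_x\ge1$ be the number of
non-ghost branches which meet it, its \emph{attaching branches}. We call $x$
\emph{free} if $(\ell_x,k_x)=(1,0)$. If $C_w$ are the normalizations of the
non-ghost components, of genera $g_w$, then
\begin{equation}\label{genus}
g-1=\sum_w(g_w-1)+\sum_x(g_x+\ell_x-1).
\end{equation}

Fix a type and a set $R$ of clusters which contains all the non-free ones. Mark
on each $C_w$ the attaching branches of the clusters in $R$. Let $\fN$ be the
classical stack of the following data: for each $w$, an object of the stack
$\fA$ with the genus, markings and weight of $C_w$; and for each $x\in R$, an
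identification of the images in $\cA$ of its attaching branches. Let $C'$ be
the disjoint union of the universal curves. If $\Theta$ is $C'$ or a divisor
containing the marked points $q$, put
\[
\Sec'(\Theta):=\Sec(\Theta)\times_{\prod_q\Sec(q)}\prod_{x\in R}\Sec(x),
\]
where $\Sec(x)$ is the fibre of $X\to\cA$ over the common image. Lemma
\ref{chart}, applied to each $w$, gives a ghost divisor $\Xi'$ on $C'$ after a
smooth base change, and a quasi-smooth morphism
\[
p':M':=\Sec'(C')\longrightarrow Z':=\Sec'(\Xi').
\]
The truncation of $M'$ is closed in a product of moduli spaces of stable maps,
so $M'$ is Deligne-Mumford. Evaluation at the clusters containing the $p_i$
gives $ev:M'\to X^k$. The relative virtual dimension of $M'$ over $\fN$ is
\begin{equation}\label{reldim}
\delta+N\sum_w(1-g_w)-N\sum_{x\in R}(\ell_x-1).
\end{equation}

Let $Y\to\fB$ be a representable morphism of finite type from a normal integral
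stack. We call $Y$ \emph{split} if the components and the branches of the nodes
of the generic fibre have no monodromy, and the $L_j$ are trivial on its
clusters. The first condition can always be achieved by a finite cover.

\begin{prop}\label{cut}
Let $Y$ be split, and form $\fN$ from its generic type. There are a morphism
$Y\to\fN$ and a morphism $Z^\dagger\to Z_Y$, which is an isomorphism on
truncations, such that $M\times_ZZ^\dagger=M'_Y$. The morphisms
$M'_Y\to Z^\dagger$ and $M'_Y\to Z'_Y$ are joined by a roof over $Y$. At points
of the generic type, the roof is compatible with the $1$-jets of the lift along
the attaching branches of the clusters in $R$.
\end{prop}

\noindent In particular, $p^!:A_*(Z_Y)\to A_*(M_Y)$ is the Gysin map of
$M'_Y\to Z^\dagger$.

\begin{proof}
The nodal locus is finite and unramified over the normal stack $Y$. So the
generic nodes extend to disjoint sections, and we can cut the family along
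them. This writes $C$ as the pushout of a prestable family $\widetilde C$,
generically $\coprod C_w$, and of families $G_x$, along the sections $q$ given
by the attaching branches. Here $G_x$ is a family of ghost curves or a copy of
$Y$.

The Picard scheme of multidegree zero is separated. Hence $L_j|_{G_x}$, and
with it $s_j|_{G_x}$, is pulled back from $Y$. Forget the attaching branches of
the clusters outside $R$, and let $st:\widetilde C\to C'$ contract the unstable
ghosts. The $(L_j,s_j)$ descend, which defines $Y\to\fN$. Since $Rst_*\cO=\cO$,
pullback by $st$ identifies $\Sec(C')$ with $\Sec(\widetilde C)$ and
$\Sec(\Xi')$ with $\Sec(st^*\Xi')$.

The section $\eta$ vanishes on each $G_x$, as the base is reduced. Using the
constant maps $\Sec(x)\to\Sec(G_x)$, put
\[
Z^\dagger:=Z_Y\times_{\prod_x\Sec(G_x)}\prod_x\Sec(x).
\]
By rigidity, $\Sec(x)\to\Sec(G_x)$ is an isomorphism on truncations. The
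pushout description of $C$ gives
$M\times_ZZ^\dagger=\Sec'(\widetilde C)=M'_Y$; note that a free cluster imposes
no condition.

The same description shows that the restriction
$Z^\dagger\to\Sec'(\Xi|_{\widetilde C})$ has relative tangent complex
\[
\operatorname{Cone}\Big(\bigoplus_xR\Gamma(G_x,f^*T\otimes\cL^{-1})
\longrightarrow\bigoplus_q(f^*T\otimes\cL^{-1})_q\Big).
\]
This has amplitude $[-1,0]$, so the restriction is smooth. Both
$\Xi|_{\widetilde C}$ and $st^*\Xi'$ satisfy the hypothesis of Lemma
\ref{smooth}. For the first, the ghost curve of $\widetilde C$ is a partial
normalization of a subcurve of $G$. For the second, $st$ contracts only
rational trees. Therefore
\[
Z^+:=Z^\dagger\times_{\Sec'(\Xi|_{\widetilde C})}
\Sec'(\Xi|_{\widetilde C}+st^*\Xi')
\]
is smooth over $Z^\dagger$ and over $Z'_Y$. Both projections restrict the same
lift, which gives the last assertion.
\end{proof}

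\subsection{Combs}

Let $N=3$. In the present terms, a comb of genus $h$ is a point of $\fB$ with a
single non-ghost component $C_0$, of genus $h$, on which no $s_j$ vanishes
identically, and with $\ell_x=1$ and $k_x\le1$ for all $x$. Let $q_x\in C_0$ be
the attaching point of $x$. Put $(v_x,m_x)=(v_i,m_i)$ if $x$ contains $p_i$,
and $(v_x,m_x)=(0,0)$ if $x$ is free.

We give the set of combs the structure of a locally closed substack
$\fK_h\subset\fB$. First take the stratum over which $R^1\tau_*\cO_C$ is flat
of rank $g-h$. There $\tau_*\cO_C$ is flat and commutes with base change, so
the ghosts contract to a flat family, again written $\tau:C\to C_0$. Next
impose the open conditions that $C_0$ is smooth, the $\tau(p_i)$ are distinct,
and no $s_j$ vanishes identically on it. Finally ask that the $L_j$ be pulled
back from $C_0$. This is a closed condition, since the Picard scheme of $C_0$
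in a fixed degree is proper and embeds in the separated Picard scheme of $C$ of
the corresponding multidegree. So $\fK_h$ consists of the combs with $L_j$
trivial on the clusters, and these include all combs in the image of $Z$.

We have $\fK_g=\fB^\circ$. Let $\fM^\circ_{h,k}$ be the stack of smooth pointed
curves of genus $h$. Up to nilpotents, $\fK_h$ is the stack of log enhancements
of degree one stable maps to the universal curve of $\fM^\circ_{h,k}$ which
take marked points to marked points. By (L1), $\fK_h\to\fM^\circ_{h,k}$ is
proper and of Deligne-Mumford type.

\begin{lemm}\label{universal}
$\fK_h$ and its formal neighbourhood in $\fB$ depend only on $g$, $h$ and
$\bm=(m_1,\dots,m_k)$.
\end{lemm}

\begin{proof}
A log map to $\cA$ is a section $\psi\in\Gamma(C,\overline{\mathcal M}_C)^J$ of
the characteristic sheaf. For a comb, $\psi$ vanishes at the generic point of
$C_0$. Let $\kappa\in\ZZ^J$ with $\langle\kappa,v_x\rangle=0$. On the dual
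graph of $x$, the piecewise linear function $\langle\kappa,\psi\rangle$ is
balanced and has slope zero along the marked leg, hence along the attaching
edge. The maximum principle gives
\begin{equation}\label{unit}
\langle\kappa,\psi\rangle=0\quad\text{near }x .
\end{equation}
Thus $\psi=0$ near $x$ if $v_x=0$. Otherwise $\psi=\psi_x\,v_x/m_x$ near $x$,
for a section $\psi_x$ of $\overline{\mathcal M}_C$ with slope $m_x$ at the
marked point. Characteristic sheaves do not change under infinitesimal
deformations, so the same description holds on the formal neighbourhood. Near
$x$, the $L_j$ are powers of the line bundle of $\psi_x$ with coprime
exponents. Hence they descend to $C_0$ exactly when this bundle does.
\end{proof}

Let $Z_h\subset Z_\cl$ be the classical preimage of $\fK_h$, and consider a
point of $Z_h$ and a cluster $x$. Let $z_j$ be local equations of the $D_j$
through $f(x)$. We consider the functions
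\[
\mu=\epsilon\prod_jz_j^{\kappa_j},\qquad \epsilon\in\cO_{X,f(x)}^*,\quad
\langle\kappa,v_x\rangle=0 .
\]
By \eqref{unit}, their pullbacks as sections of the log structure are
invertible functions near $x$. The point is \emph{immersive at $x$} if some
$f^*\mu$ has nonzero derivative along $C_0$ at $q_x$. It is \emph{immersive} if
this holds at every cluster which is a curve. Taking $\kappa=0$ shows that this
is so whenever $C_0\to X$ is an immersion.

The condition depends only on the $1$-jet of the lift at $q_x$. The $1$-jets
with a given value form a torsor under
$\operatorname{Hom}(T_{q_x}C_0,T_{f(x)})$, and the forms $d\log\mu$ span a
subspace of $T^\vee_{f(x)}$ of dimension at least $2$. Hence
\begin{equation}\label{codim}
\text{the non-immersive $1$-jets have codimension at least }2 .
\end{equation}

Part (2) below is a logarithmic form of the familiar fact that a ghost attached
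at an immersed point cannot be smoothed; compare \cite{Zin11,ES}.

\begin{prop}\label{comb}
{\rm(1)} The morphism $Z_h\to\fK_h$ is smooth.

{\rm(2)} The immersion $Z_h\to Z_\cl$ is open at every immersive point.
\end{prop}

\begin{proof}
(1) Let $B'\to B$ be a surjection of Artin local rings. Take a $B$-point of
$Z_h$ and an extension to $B'$ of its image in $S\times_\fM\fK_h$. By Lemma
\ref{smooth} (2), the point comes from a lift on the formal completion of $C_B$
along $\Xi$. Since $\tau_*\cO_C=\cO_{C_0}$ and the map to $\cA$ descends, this
lift descends to the completion of $C_{0,B}$ at the finite set $\tau(\Xi)$.
That formal scheme is affine and $X\to\cA$ is smooth, so the lift extends over
$B'$. Pull it back and restrict it to $\Xi$.

(2) We must show that a $B$-point of $Z$ centred at an immersive point lies
over $\fK_h$. Extend it to a lift $\hat f$ on the formal completion. For each
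ghost cluster $x$, a suitable $\hat f^*\mu$ is a function on the completion of
$C_B$ along $x$ which reduces, after subtracting a constant, to a uniformizer
of $C_0$ at $q_x$. By the theorem on formal functions, $\tau_*\cO_{C_B}$
surjects onto the structure sheaf of the closed fibre $C_0$. By cohomology and
base change, $R^1\tau_*\cO_{C_B}$ is flat over $B$. Finally
$L_j=\hat f^*\cO(D_j)$ is trivial on the completion along $x$, so it descends.
\end{proof}

\subsection{The decomposition}\label{ss:decomp}

Let $N=3$, and let $Z_h^\circ$ be the largest open substack of $Z_\cl$
contained in $Z_h$. It contains the immersive points. For $h=g$ it is the whole
preimage of $\fB^\circ$.

For $h<g$, let $b:\widetilde\fB\to\fB$ be the blow-up of the schematic closure
of $\fK_h$. Let $\overline E$ be the exceptional divisor and $E$ its part over
$\fK_h$. By Proposition \ref{comb}, the truncation of $Z_{\widetilde\fB}$ over
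$Z_h^\circ$ is $Z_h^\circ\times_{\fK_h}E$, which is smooth over the Cartier
divisor $E$. The obstruction sheaf $Ob=h^1(T_{Z/\fB})$ has rank $3(g-h)$ there,
by \eqref{H1}. So (I3) gives
\begin{equation}\label{excess}
[Z]\virt|_{Z_h^\circ}=b_*\big(\theta\cap[Z_h^\circ\times_{\fK_h}E]\big),\qquad
\theta:=c_{3(g-h)-1}\big(Ob-\cO(\overline E)\big).
\end{equation}

For each component of $E$ choose a split finite cover $Y_i$ of its closure in
$\overline E$. Let $Y_i^\circ$ be the preimage of $E$, and write $[E]$ as the
pushforward of $\sum_ir_i[Y_i^\circ]$ with $r_i\in\QQ$. Restriction to the
curves $G_x$ identifies $Ob$ over $Y_i^\circ$ with
\begin{equation}\label{Ob}
\bigoplus_x\EE_x^\vee\otimes T_{f(x)},
\end{equation}
where $\EE_x$ is the Hodge bundle of $G_x$. We use \eqref{Ob} to extend
$\theta$ to $Z_{Y_i}$. Let $W_i\subset Z_{Y_i}$ be the closure of the preimage
of $Y_i^\circ$, and let $\zeta^h\in A_*(Z)$ be the pushforward of
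$\sum_ir_i\,\theta\cap[W_i]$.

By \eqref{excess}, $\zeta^h$ agrees with $[Z]\virt$ on $Z_h^\circ$. It vanishes
on $Z_{h'}^\circ$ for $h'\ne h$, because this open substack is disjoint from
$Z_h$. By excision,
\[
\zeta^{rest}:=[Z]\virt-[Z^{red}]-\sum_{h<g}\zeta^h
\]
comes from the closed substack $Z^{rest}:=Z\setminus\coprod_{h\le g}Z_h^\circ$.

For $N\le2$ we put $\zeta^h=0$ and let $Z^{rest}$ be the preimage of
$\fB\setminus\fB^\circ$. Again $\zeta^{rest}$ comes from $Z^{rest}$. In both
cases we obtain \eqref{decomp} with
\[
A^h:=p^!\zeta^h,\qquad A^{rest}:=p^!\zeta^{rest}.
\]

\section{Contribution from reduced part: Proof of Theorem \ref{main} (3)}
\label{s:red}

In genus zero $Z\to\fB$ is smooth, so $Z^{red}=Z$. Now let $g=1$ and
$D=\varnothing$, and let $X\subset\PP^n$ be cut out by a regular section of
$\cV=\bigoplus_i\cO(d_i)$. We weight curves by degrees. Let
$\widetilde\fM\to\fM$ be the Vakil-Zinger blow-up and
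$\widetilde{\mathcal M}^{red}$ the desingularized main component for $\PP^n$.
The class of \cite{CM,LO} is the pushforward of the localized Euler class of
the induced section of the vector bundle $\pi_*f^*\cV$ on
$\widetilde{\mathcal M}^{red}$.

Since $\widetilde\fM\to\fM$ is proper and birational, we may compute our class
after base change to $\widetilde\fM$. For $U=X$, $\PP^n$ or the total space
$|\cV|$, define $M_U\to Z_U$ using one ghost divisor, chosen for $\PP^n$. Put
$M_U^{red}:=M_U\times_{Z_U}Z_U^{red}$.

We use the local equations of Hu and Li \cite{HL}; see \cite[Section 2]{LO} for
marked points. Let $A$ be a sum of disjoint sections which meets exactly the
non-ghost components, on a base smooth over $\widetilde\fM$. Then locally
$R^1\pi_*\cO(A)\cong\cO/(t)$, where $t$ is a non-zero-divisor independent of
$A$. Take $A$ disjoint from $\Xi$. Adding sections to $A$ induces a surjection
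$\cO/(t)\to\cO/(t)$, hence an isomorphism. For large $A$ we have
$R^1\pi_*\cL^{-1}(A)=0$, so $R^1\pi_*\cO(A)=R^1\pi_*\cO_\Xi$. It follows that,
for every such $A$ and all $r\ge1$, the surjections
\begin{equation}\label{HL}
R^1\pi_*\cO(A)\to R^1\pi_*\cO(rA)\to R^1\pi_*\cO_\Xi
\end{equation}
are isomorphisms.

A perfect complex in degrees $\le1$ with $h^1=\cO/(t)$ is locally the sum of
$[\cO\xrightarrow{t}\cO]$ and a complex in degrees $\le0$. Its total space is
smooth over $\{ty=0\}$, and its main component $\{y=0\}$ is smooth over the
base. Since $t$ is a non-zero-divisor, a morphism of such complexes which is an
isomorphism on $h^1$ takes $y$ to a unit multiple of $y$ near $\{t=0\}$. We
draw two conclusions.

First, consider the transversal square $X=\PP^n\times_{|\cV|}\PP^n$. Near any
finite subset of $X$ it is \'etale over a transversal square of vector spaces.
\'Etale maps of targets induce \'etale maps of the stacks $Z$, and
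$Z_{\mathbb A^a}$ is the total space of $R\pi_*\cO_\Xi^{\oplus a}$. Hence the
$Z_U^{red}$ are smooth and form a derived Cartesian square. The $M_U$ and the
$Z_U$ also form such squares, so
\[
M_X^{red}=M_{\PP^n}^{red}\times_{M_{|\cV|}^{red}}M_{\PP^n}^{red}.
\]

Second, let $U=\PP^n$ or $|\cV|$, and let $A$ be the preimage of a general
hyperplane. Locally $M_U$ is open in the total space of a sum of complexes
$R\pi_*\cO(rA)$ over the stack of pairs $(C,A)$, and the restriction to $\Xi$
is linear. By \eqref{HL}, $M_U^{red}$ is the smooth locus on which all the
coordinates $y$ vanish. Thus $M_{\PP^n}^{red}=\widetilde{\mathcal M}^{red}$,
and $M_{|\cV|}^{red}$ is the total space of $\pi_*f^*\cV$ over it.

Therefore $M_X^{red}$ is the derived zero locus of the section of
$\pi_*f^*\cV$. As $Z_X^{red}$ is smooth, $p^![Z_X^{red}]$ is the virtual class
of this zero locus, which is the localized Euler class. \qed

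\section{Contribution from remaining part: Proof of \eqref{A:rest}}
\label{s:rest}

A class on a stack over $X^k$ is \emph{small} if it vanishes over the
complement of a closed subset of $X^k$ of dimension less than $e$. Sums, Gysin
pullbacks and proper pushforwards over $X^k$ preserve smallness. By excision,
$ev_*$ kills every small class in $A_e(M)$. So \eqref{A:rest} follows from the
next proposition.

\begin{prop}\label{vanishing}
If $N\le3$, then $p^!\zeta$ is small for every $\zeta\in A_*(Z^{rest})$.
\end{prop}

We begin with a variant of Manolache's virtual pushforward argument
\cite{Man}. All stacks in it are of finite type with affine stabilizers.

\begin{lemm}\label{small}
Let $p':M'\to Z'$ be quasi-smooth of relative virtual dimension $r$, where $M'$
is a Deligne-Mumford stack over $X^k$. Let $W'\subset Z'$ be closed with
$\dim W'+r<e$. Then $p'^!\zeta$ is small for every $V\to W'$ and every
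$\zeta\in A_*(V)$.
\end{lemm}

\begin{proof}
We use noetherian induction on $W'$. Let $\widetilde W\to W'$ be a functorial
resolution of singularities. By excision, $\zeta$ is the sum of a class over a
nowhere dense closed subset of $W'$ and the pushforward of a class
$\tilde\zeta$ on $\widetilde V=V\times_{W'}\widetilde W$. The graph
$\gamma:\widetilde V\to\widetilde V\times\widetilde W$ is quasi-smooth, and
$\tilde\zeta=\gamma^!(\tilde\zeta\times[\widetilde W])$. Hence
\[
p'^!\tilde\zeta=\gamma^!\big(\tilde\zeta\times p'^![\widetilde W]\big).
\]
The class $p'^![\widetilde W]$ lives on a Deligne-Mumford stack and has
dimension less than $e$. It is therefore small.
\end{proof}

\subsection{Gluing data of a cluster}

Fix a type, with positions $V_F$ as in (L3), and a cluster $x$. Let $n\le3$ be
the number of the $s_j$ which vanish on $x$. The slopes and positions at $x$
lie in the corresponding lattice $\ZZ^n$, which we regard as a sublattice of
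$\ZZ^3$. Put $\TT=\Gm^3$ and $\TT_q:=\TT/\nu_q(\Gm)$.

Suppose that $x$ is a curve. Its \emph{legs} are its attaching points and its
marked points. A \emph{decoration} is a nodal curve with the dual graph of $x$,
together with a rational map $\phi_F:F\dashrightarrow\TT$ of divisor
$\sum\nu_q\,q$ on each normalized component. The leading coefficient
$\phi_F(q)\in\TT_q$ does not depend on a local coordinate, and we require it to
agree on the two branches of each node. Let $\Gamma_x\subset\TT^{\ell_x}/\TT$
be the constructible set of tuples which represent the leading coefficients of
a decoration at the attaching points.

If $x$ is a node, let $\Gamma_x\subset\TT^2/\TT$ consist of the pairs with the
same image in $\TT_q$. If $x$ is a marked point, let $\Gamma_x$ be a point. In
all cases $\Gamma_x\subset(\Gm^n)^{\ell_x}/\Gm^n$. Put $a_x:=\dim\Gamma_x$.

The group $\Gm$ acts on decorations by
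\begin{equation}\label{action}
\phi_F\longmapsto t^{V_F}\phi_F ,
\end{equation}
because $V_{F'}-V_F\in\ZZ\nu_q$ at each node. Hence $\Gamma_x$ is invariant
under multiplication by $(t^{V_{w(q)}})_q$, where $C_{w(q)}$ contains the
attaching branch $q$. The same is true if $x$ is a point.

\begin{lemm}\label{isotropy}
Let $x$ be a cluster which is not free. Then
\[
a_x\le2\ell_x+k_x-3 .
\]
If $V_w=0$ for all non-ghost components, the inequality is strict unless
$(\ell_x,k_x)=(1,1)$.
\end{lemm}

\begin{proof}
If $\ell_x=1$, then $a_x=0$ and both claims are clear. For a node we have
$a_x\le1$, and $a_x=0$ if all $V_w$ vanish, since the slope is then zero. So
let $x$ be a curve with $\ell_x\ge2$. The trivial bound $a_x\le n(\ell_x-1)$
proves both claims if $n=0$. It proves the first claim if $n=1$, or if $n=2$
and $k_x\ge1$.

Let $\Omega=d\log t_1\wedge d\log t_2\wedge d\log t_3$ on $\TT$. If
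$\nu_q\ne0$, the contraction $\iota_{\nu_q}\Omega$ is a symplectic form on the
two-dimensional torus $\TT_q$. Consider a family of decorations over a smooth
variety $B$. The form $\phi_F^*\Omega$ has logarithmic poles along the sections
$q$, with residues $\phi_F(q)^*\iota_{\nu_q}\Omega$. These are also the
residues of its image in $\omega_{F/B}(\sum q)\otimes\Omega_B^2$, so their sum
is zero. We sum over $F$. The two branches of a node cancel, and we get
\begin{equation}\label{residue}
\sum_{\text{legs }q}\phi(q)^*\iota_{\nu_q}\Omega=0\quad\text{on }B .
\end{equation}
Let $\Lambda\subset\prod\TT_q$ be the set of leading coefficients of
decorations at the legs of nonzero slope. By \eqref{residue} it is isotropic,
so $\dim\Lambda\le\ell_x+k_x$. Let $\Lambda'$ be its projection to the factors
of the attaching points. If all attaching slopes are nonzero, then
\begin{equation}\label{abound}
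a_x=\dim\Lambda'+\ell_x-3\le2\ell_x+k_x-3 .
\end{equation}

If $n=3$, all attaching slopes are nonzero, because at most two of the $s_j$
vanish identically on a non-ghost component. Let $n=2$ and $k_x=0$. Contracting
\eqref{residue} with the translation in $t_3$ gives
$\sum_q\nu_q\wedge d\log\lambda_q=0$ for the tuples $(\lambda_q)$ representing
points of $\Gamma_x$. If some attaching slope is nonzero, this improves the
trivial bound to $2\ell_x-3$. Otherwise all slopes vanish by the maximum
principle, every decoration is constant, and $a_x=0$. This proves the first
claim.

Now suppose that all $V_w$ vanish and $n\ge1$. Every position $V_F$ in $x$ lies
in $\ZZ_{>0}^n$. An attaching slope on $F$ is a nonzero multiple of $V_F$, so
\eqref{abound} applies and the action \eqref{action} is trivial on $\Lambda'$.
If $v_i$ and $V_F$ are linearly independent for some marked point $p_i\in F$,
the action has one-dimensional orbits on $\Lambda$. Then
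$\dim\Lambda'<\dim\Lambda$, and \eqref{abound} is strict.

Otherwise the slope of every leg on $F$ is a multiple of $V_F$. For two indices
$j,j'$ let $\rho$ be the maximum of $V_{F,j}/V_{F,j'}$. The linear form
$\xi\mapsto\rho\xi_{j'}-\xi_j$ is nonnegative on all $V_F$. If it vanishes on
$V_F$, then it vanishes on the slopes of the legs of $F$ and is nonnegative on
the other slopes of $F$. These slopes have sum zero, so the form vanishes on
all of them, and on the neighbouring positions. By connectedness it vanishes
everywhere on $x$. Thus all slopes lie on one line, and every decoration takes
values in one coset of a one-dimensional subtorus. This gives
$a_x\le\ell_x-1$. The slopes of the legs have sum zero, so $k_x\ge1$. Therefore
$\ell_x-1<2\ell_x+k_x-3$.
\end{proof}

\subsection{The dimension count}

Let $Y$ be split and let $R$ be the set of non-free clusters. Let $e'$ be the
sum of \eqref{reldim} and the dimension of the closure of the image of
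$Y\to\fN$.

\begin{lemm}\label{count}
If $N\le3$, then $e'\le e$. Equality requires that the generic type be a comb,
and, if $N\le2$, that it have no ghost.
\end{lemm}

\begin{proof}
The slope at a free cluster is zero, since the $L_j$ have degree zero on the
ghosts. Hence the marked curves $C_w$ determine the pairs
$(L_j,\sigma_{w,j})=(\cO(\sum\nu_{q,j}q),1)$, and thus the maps $C_w\to\cA$.
These marked curves form a stack of dimension
$\sum_w(3g_w-3)+\sum_{x\in R}\ell_x$.

Trivializing the $L_j$ on a ghost cluster turns the $\sigma_{F,j}$ into a
decoration. By (L3), the identification of the images of the attaching branches
of any $x\in R$ is therefore a point of $\Gamma_x$. Put $\varepsilon=1$ if some
$V_w\ne0$, and $\varepsilon=0$ otherwise. If $\varepsilon=1$, the elements
$(t^{V_w})_w$ form a one-dimensional group of automorphisms of the maps
$C_w\to\cA$ which preserves $\prod\Gamma_x$. So over fixed marked curves, the
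image in $\fN$ of the points of the generic type has dimension at most
$\sum a_x-\varepsilon$. With \eqref{genus} and \eqref{reldim} we obtain
\begin{equation}\label{edefect}
e'-e\le\sum_{x\in R}(a_x+3-2\ell_x-k_x)-\varepsilon-(3-N)\sum_xg_x .
\end{equation}
By Lemma \ref{isotropy}, no term is positive. If all terms vanish, then
$\varepsilon=0$ and $(\ell_x,k_x)=(1,1)$ for all $x\in R$, so the type is a
comb. A ghost curve of a comb has positive genus by stability, which gives the
claim for $N\le2$.
\end{proof}

\noindent If we add one free cluster to $R$, the right side of
\eqref{edefect} increases by $1$.

\begin{proof}[Proof of Proposition \ref{vanishing}]
By noetherian induction and excision, it suffices to treat the classes on an
integral closed substack of $Z^{rest}$, modulo classes on smaller closed
substacks. We may also pass to a finite cover. So we can assume that
$\zeta\in A_*(W)$, where $Y$ is split and finite over $\fB$, and
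$W\subset Z^{rest}_Y$ is integral and dominates $Y$. Here the $L_j$ are trivial
on the generic clusters because these admit constant lifts to $X$.

If $N=3$ and the generic type is a comb, then by Proposition \ref{comb} the
general point of $W$ fails to be immersive at some cluster $x_0$. In this case
let $R$ consist of $x_0$ and the non-free clusters, so that $e'\le e+1$. In all
other cases let $R$ consist of the non-free clusters, so that $e'<e$ by Lemma
\ref{count}.

Take the roof $Z^+$ of Proposition \ref{cut}. Let $W^+\subset Z^+$ be the
preimage of $W$, let $\zeta^+$ be the pullback of $\zeta$, and let $W'$ be the
closure of the image of $W^+$ in $Z'$. Every component of $W^+$ dominates $W$.
At its general point $C'$ is smooth and $\Xi'$ is finite. So $Z'\to\fN$ is
smooth there, and so is the map to the $1$-jets at the attaching branch of
$x_0$. Let $r$ be the relative virtual dimension of $p'$. Then
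$\dim W'+r\le e'$, and in the comb case $\dim W'+r\le e'-2$ by \eqref{codim}.
In all cases $\dim W'+r<e$, so $p'^!\zeta^+$ is small by Lemma \ref{small}.

Finally, $M'_Y\to Z^+$ factors through a section $s$ of the smooth morphism
$M'\times_{Z'}Z^+\to M'_Y$. Hence $p^!\zeta=s^!p'^!\zeta^+$ is small.
\end{proof}

\section{Contribution from comb part: Proof of \eqref{A:comb} and
\eqref{A:const}}\label{s:comb}

In this section $N=3$. Let $\Bun$ be the stack of bundles $V$ of rank $3$ and
degree $\delta$ on pointed prestable curves of genus $h$. It is smooth over the
stack of curves, and its part $\Bun^\circ$ over $\fM^\circ_{h,k}$ is
irreducible. On $E\times_{\fM_{h,k}^\circ}\Bun^\circ$ put
\[
\theta(V):=c_{3(g-h)-1}\big(\pi_*(R^1\tau_*\cO_C\otimes V)-\cO(\overline E)\big).
\]
Since $\dim E=3g-4+k$, the pushforward of this class has the dimension of
$\Bun^\circ$. We define $c_{g,h}$ by
\begin{equation}\label{defc}
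pr_*\big(\theta(V)\cap[E\times_{\fM_{h,k}^\circ}\Bun^\circ]\big)
=c_{g,h}\,[\Bun^\circ].
\end{equation}

By Lemma \ref{universal}, $c_{g,h}$ depends only on $g$, $h$, $\bm$ and
$\delta$, and it is defined for every integer $\delta$. Over $Y_i^\circ$ the
bundle $\pi_*(R^1\tau_*\cO_C\otimes V)$ is
$\bigoplus\EE_x^\vee\otimes V_{q_x}$. On a fixed curve $c(V)=1+\delta[pt]$ in
cohomology, so $c_{g,h}$ is a polynomial in $\delta$.

A marked point with $m_i=0$ does not affect $c_{g,h}$. Indeed, adding such a
point replaces $E$ by the universal curve over $E$, restricted to the locus
where the images of the marked points in $C_0$ are distinct. This curve maps
with degree one to the pullback of $C_0$, and $\theta(V)$ is a pullback.

\begin{proof}[Proof of \eqref{A:comb}]
Apply Proposition \ref{cut} to $Y_i$, with $R$ the set of non-free clusters.
Then $\fN$ is the stack $\fA$ for genus $h$, and
$M'_\cl=\overline M_{h,k}(X,\beta)$.

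The morphism $Y_i\to\fN$ is proper and of Deligne-Mumford type. To see this,
let $\fN^+$ be the analogue of $\fN$ with all attaching branches marked, times
the moduli spaces of stable curves of the ghost clusters. The proper morphism
$Y_i\to\fA$ factors through the separated gluing morphism $\fN^+\to\fA$. So
$Y_i$ is proper over $\fN^+$, which is proper over $\fN$.

Regard $\fM_{h,k}^\circ$ as the locally closed substack of $\fN$ of smooth
curves with $\operatorname{div}s_j=\sum v_{ij}p_i$. Its preimage in $Y_i$ is
$Y_i^\circ$. Let $W'\subset Z'$ and $W_i'\subset Z'_{Y_i}$ be the closures of
its preimages. The classes $[W_i]$ and $[W_i']$ have the same pullback to the
roof, so $p^![W_i]=p'^![W_i']$.

The bundle $V=f^*T$ lifts $p'$ to a quasi-smooth morphism
$\hat p:M'\to Z'\times\Bun$. Here the product is over the stack of curves, and
we replace $\Bun$ by an open substack of finite type. Extend $\theta(V)$ over
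$Y_i$ by the formula $\bigoplus\EE_x^\vee\otimes V_{q_x}$. By \eqref{Ob}, $A^h$
is the pushforward to $M$ of
\[
\sum_ir_i\,\hat p^!\big(\theta(V)\cap[W_i'\times\Bun]\big).
\]
The pushforward of $\sum r_i\,\theta(V)\cap[W'_i\times\Bun]$ to $W'\times\Bun$
is top-dimensional. So it is determined over the dense open substack
$\fM^\circ_{h,k}$ of the base, and by \eqref{defc} it is
$c_{g,h}[W'\times\Bun]$. Therefore the pushforward of the displayed class to
$p'^{-1}(W')$ is
\begin{equation}\label{push}
c_{g,h}\,p'^![W'] .
\end{equation}
By (L1), the stack $Z^{red}$ for genus $h$, formed with $\Xi'$, is proper and
birational over $W'$. Thus $p'^![W']$ is the pushforward of
$[M_h^{red}]\virt$. Applying $ev_*$ gives \eqref{A:comb}.
\end{proof}

Let $U_h\subset M_h$ be the open substack of embeddings of smooth curves not
contained in $D$. Let $U_{g,h}\subset M_g$ be the set of maps whose image
cycle, with the images of the marked points, is such a pointed curve. These
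maps are immersive combs, so $U_{g,h}$ is open in $p^{-1}(Z_h^\circ)$, and
$[M_g]\virt=A^h$ on it. Restricting \eqref{push} to $U_h$ gives the following.

\begin{coro}\label{local}
The pushforward of $[U_{g,h}]\virt$ to $U_h$ is $c_{g,h}[U_h]\virt$.
\end{coro}

\subsection{Computation of the constants}

Put $c_{h,h}=1$ and
\[
\Phi(h,\bm,\delta):=\frac{\sum_{g\ge h}c_{g,h}u^{2g-2h}}
{\sS(u)^{2h-2+\delta}\prod_i\sS(m_iu)} .
\]
The coefficients of $\Phi$ are polynomials in $\delta$, and \eqref{A:const}
says that $\Phi=1$. We may assume that all $m_i$ are positive, and we put
$|\bm|=\sum m_i$. From now on $D$ is smooth, so the log virtual classes may be
replaced by the relative ones \cite{AMW}.

We use Bousseau's formula \cite[Section 4]{Bou} in the following case. Consider
$\PP^1\times\PP^1$ relative to $\{0,\infty\}\times\PP^1$, and curves of degree
$d\ge1$ over the first factor and degree $1$ over the second. Fix ordered
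contact orders $\mu$ and $\nu$ along the two divisors. Let $N_g$ be the genus
$g$ invariant with insertion $(-1)^g\lambda_g$, a point condition at every
contact point, and one interior point condition. Then
\begin{equation}\label{Bousseau}
\sum_gN_gu^{2g}=\prod_i\sS(\mu_iu)\prod_j\sS(\nu_ju).
\end{equation}

\begin{lemm}\label{base}
If $d=|\bm|\ge1$, then $\Phi(0,\bm\cup1^d,2)=1$.
\end{lemm}

\begin{proof}
Take $X=(\PP^1)^3$, $D=\{0,\infty\}\times(\PP^1)^2$ and $\beta=(d,1,0)$, with
contact orders $\bm$ and $1^d$. Then $\delta=2$. Fix the second coordinate of
every contact point, and impose one interior point, all in general position.
The third factor contributes the obstruction bundle $\EE^\vee$, so the
invariant is $N_g$.

The image cycle of a map satisfying the constraints is an effective divisor of
the given bidegree on a fixed $\PP^1\times\PP^1$. Suppose it contained one
boundary curve. Its other components would be lines through the prescribed
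points of the other boundary curve, and it would miss the interior point. So
the constraints determine its equation. It is the graph of the rational
function with the prescribed zeros and poles and one prescribed value. This is
a transversal solution in the smooth space $U_0$. By Corollary \ref{local},
$N_g=c_{g,0}$, and we conclude by \eqref{Bousseau}.
\end{proof}

\begin{lemm}\label{glue}
Let $\Sigma_0=\Sigma\cup\PP^1$ be a smooth projective curve with a line
attached at one point, and let $P$ be a finite set of smooth points of
$\Sigma_0$. Let $B_0\to\Sigma_0$ be a finite cover by a connected nodal curve
of arithmetic genus $h$, which is \'etale over the node and has no other nodes.
Let $\bm$ list its ramification indices over $P$. For a component $B_w$ of
genus $h_w$, let $\bm_w$ list its ramification indices over $P$ and over the
node. Then for all integers $\delta_w$,
\[
\Phi\Big(h,\bm,\sum_w\delta_w\Big)=\prod_w\Phi(h_w,\bm_w,\delta_w).
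\]
\end{lemm}

\begin{proof}
The denominators of $\Phi$ satisfy this identity, because
$2h-2=\sum(2h_w-2)+2\#\{\text{nodes}\}$. So we compare the numerators.

Let $\Sigma_t$ be the degeneration of $\Sigma$ to the normal cone of the
attaching point, and extend $P$ to disjoint sections $P_t$. Put
$X_t=\Sigma_t\times\PP^2$ and $D_t=P_t\times\PP^2$. A general map
$B_0\to\PP^2$ of large multidegree $(e_w)$ gives an embedding $B_0\subset X_0$.
The cover, with its ramification over $P$, and the map to $\PP^2$ both deform
without obstruction. So the deformations of the pointed curve $B_0$ form a
space $U$ which is smooth over the $t$-line, with fibres of the expected
dimension. The fibre $U_0$ is the transversal fibre product of the spaces
$U_{h_w}$ of the components, taken relative to $D_0$ and the double locus.

Restrict Li's moduli space of genus $g$ maps to this family \cite{Li} to those
maps whose pointed image cycle is close to $B_0$ in the classical topology.
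Near a smooth point of $B_0$ such a cycle is a graph over a coordinate disc.
Near a node it is a graph over $\Sigma_t$. So the cycle belongs to $U$, and we
get a proper continuous map to a neighbourhood of $B_0$ in $U$. We push the
virtual classes forward in Borel-Moore homology.

For $t\ne0$ we obtain $c_{g,h}[U_t]$ by Corollary \ref{local}, which
specializes to $c_{g,h}[U_0]$. By the cycle version of the degeneration formula
\cite{Li}, the specialization of the virtual class is also a sum over
splittings of the domain. Each term is the Gysin pullback along the diagonal of
the product of the relative virtual classes, multiplied by the contact orders
along the double locus and divided by the number of relabellings. Near $B_0$
these contact orders are $1$, at distinct points. The connected pieces are
combs on deformations of the $B_w$, of genera $g_w$ with
$\sum(g_w-h_w)=g-h$. By Corollary \ref{local} each such splitting contributes
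$\prod c_{g_w,h_w}[U_0]$.

This proves the identity when the $\delta_w$ are the log degrees of the $B_w$.
These are $3e_w$ plus constants, for arbitrary large $e_w$. By polynomiality
the identity holds for all $\delta_w$.
\end{proof}

\begin{proof}[Proof of \eqref{A:const}]
Let $d=|\bm|\ge1$. In Lemma \ref{glue} take $\Sigma=\PP^1$ and
$P=\{0\}\subset\Sigma$. Over $\Sigma$ take the cover given by a polynomial with
zeros of orders $\bm$, and attach the line at a general point. Give this
component $\delta_w=2$, so that its factor is $1$ by Lemma \ref{base}.

First take $d$ disjoint sheets over the attached line. For $d=1$ we get
$\Phi(0,(1),\delta+2)=\Phi(0,(1),\delta)$. By polynomiality
$\Psi:=\Phi(0,(1),\delta)$ does not depend on $\delta$. For general $d$ we get
$\Phi(0,\bm,\delta)=\Psi^d$. Lemma \ref{base} gives
$\Psi^2=\Phi(0,(1,1),2)=1$. Since $\Psi$ has constant term $1$, it equals $1$.
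Thus $\Phi(0,\bm,\delta)=1$ for $|\bm|\ge1$.

Next let $h\ge1$ and $d\ge2$. Over the attached line take a connected double
cover of genus $h-1$ and $d-2$ disjoint sheets. Then
\[
\Phi(h,\bm,\delta)=\Phi(h-1,(1,1),\delta-2),
\]
which is $1$ by induction on $h$. The same covers with $P=\varnothing$ show
that $\Phi(h,\varnothing,\delta)=1$ for all $h\ge0$.

Finally let $\Sigma$ have genus $h$, and take $B_0=\Sigma_0$ and
$P=\varnothing$. This gives
$\Phi(h,(1),\delta)\,\Psi=\Phi(h,\varnothing,\delta)=1$, which is the last
case.
\end{proof}

Equations \eqref{decomp}--\eqref{A:const} and Section \ref{s:red} together
prove Theorem \ref{main}.

\end{document}
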